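# An analytic quantum Leray–Hirsch theorem for arbitrary projective bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X be a smooth projective variety with convergent quantum cohomology, and let V be any vector bundle on X. We express all solutions of the quantum differential equation of ℙ(V) by an absolutely convergent series of integrals of solutions for X. No splitting or positivity is required. It follows that the big quantum cohomology of ℙ(V) converges, that the formal Iritani–Koto decomposition has an analytic lift matching Orlov's decomposition, and that Gamma conjecture II passes from X to ℙ(V).

## 1. Introduction

Let π: P = ℙ(V) → X be the bundle of lines in a vector bundle of rank r ≥ 2. The problem is to integrate the quantum differential equation (qDE) of P in terms of that of X.

**Previous results.**

- Cotti [Co, Thm. 5.6] treats Fano bundles over a product X of Fano varieties, where V is a sum of 𝒪 and external products of negative fractional powers of the anticanonical bundles. At points of π\*H²(X), he shows that the master functions of P (one scalar component of the solutions) lie in the span of Borel multitransforms of master functions of the factors.
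- Koto [Ko] proves that convergence passes from X to split toric bundles. Other convergence theorems [Ir07, Ir26, LLYZ] concern special classes of varieties.
- For arbitrary V, Iritani and Koto [IK] decompose the quantum D-module of P formally; a non-Archimedean version is in [KKPY]. In [IK, Rem. 1.11] they predict a complex-analytic lift compatible with Orlov's decomposition [Or].
- Shen and Shoemaker [SS] match asymptotics with Orlov's decomposition after discarding all curves not contained in fibres.
- Gamma conjecture II is known for Grassmannians [GGI], toric Fano manifolds [FZ], quadrics [HK], del Pezzo surfaces [HKLSu], Milnor hypersurfaces [HKLSo] and the example in [Li]. The introduction of [HKLSo] (October 2026) records the passage from a base to a projective bundle as unresolved.

**New results.** Theorem A removes Cotti's splitting, proportionality and Fano hypotheses. It gives the whole fundamental solution on an open subset of the big quantum cohomology, and proves the prediction of Iritani and Koto. Theorem B shows that projective bundles inherit Gamma conjecture II. Theorem A is local in the parameters, so we complement it by Theorem C. This gives a closed formula for exactly the master functions, at every point of H²(P), for a class of split bundles strictly containing Cotti's.

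The idea of reconstructing quantum cohomology from Orlov's decomposition by a Riemann–Hilbert problem was proposed for blow-ups by Iritani [Ir23], following Dubrovin. The use of formal Birkhoff factorization follows [HYZZ] and [IK, §5.8].

## 2. Statements

### 2.1 Notation

For a smooth connected projective variety Y, let $H_Y=H^{\rm ev}(Y,\mathbb C)$, with homogeneous basis $\phi_\alpha$. Let $D$ be multiplication by $k$ on $H^{2k}$, and $\mu=D-\frac12\dim Y$. Curve classes are taken modulo torsion.

We call Y **convergent** if, for some Kähler class ω and constant C,
$$|\langle\phi_{\alpha_1},\dots,\phi_{\alpha_n}\rangle_{0,n,d}|\le n!\,C^{\,n+\omega\cdot d}\qquad(n\ge3).$$
This is convergence of big quantum cohomology near the large radius limit. Let $M_Y\subset H_Y$ be the connected domain of absolute convergence. The qDE is
$$z\partial_z\eta=(z^{-1}\mathsf E\star-\mu)\eta,\qquad \mathsf E=c_1(Y)+(1-D)\tau,\qquad z\in\widetilde{\mathbb C^*}.$$
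Cotti's variable is our $-1/z$.

Put $A=H_X$ and regard $H_P$ as an $A$-algebra. Let $p=c_1(\mathcal O(1))$, and let $\delta_1,\dots,\delta_r$ be the Chern roots of V, so that $\prod_i(p+\delta_i)=0$. Twisting V by a line bundle does not change P. Except in Theorem C, we therefore assume that $V^\vee$ is globally generated.

Choose ample integral classes $\omega_1,\dots,\omega_\rho$ forming a basis of $NS(X)_{\mathbb Q}$. Weight a curve class $d$ of X by $x^d=\prod_l x_l^{\omega_l\cdot d}$, which determines $d$. Weight a class β of P by $x^{\pi_*\beta}$. For Y = X or P, Givental's fundamental solution $L_Y(x,\tau,z)=1+O(1/z)$ satisfies (see [IK, §2.2])
$$\partial_\alpha L=-z^{-1}(\phi_\alpha\star)L,\qquad x_l\partial_{x_l}L=-z^{-1}\big((\omega_l\star)L-L\,\omega_l\big).\tag{1}$$
Moreover $L1=1-\tau/z+O(z^{-2})$, the Poincaré adjoint of $L(z)$ is $L(-z)^{-1}$, and $L_X(0,\tau,z)=e^{-\tau/z}$. The operator
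$$S_Y(x,\tau,z)=(2\pi)^{-\dim Y/2}\,L_Y(x,\tau,z)\,z^{-\mu}z^{c_1(Y)}\widehat\Gamma_Y$$
is a fundamental solution of the qDE, where $\widehat\Gamma_Y$ is the Gamma class.

We omit $x$ when all $x_l=1$. By the divisor equation, if all $x_l\neq0$, then
$$S_Y(\tilde\tau,z)=S_Y(x,\tau,z)\,e^{-\sum\omega_l\log x_l},\qquad \tilde\tau=\tau+\textstyle\sum\omega_l\log x_l.\tag{2}$$
Iritani's integral structure [Ir09] assigns to a K-class F the solution $S_Y\,{\rm Ch}(F)$, where ${\rm Ch}=(2\pi\mathrm i)^D{\rm ch}$.

If X is convergent, then $\star$ and $L_X$ are holomorphic near every point $(0,\sigma)$ with $\sigma\in A$, for all $z\ne0$. Indeed, the dimension axiom allows only $O(1+\omega\cdot d)$ insertions of degree ≥ 4 in curve degree $d$. So $\star$ converges for bounded σ and small $x$. Then $L_X$ converges because it is a power series solution of the logarithmic system (1).

For $j\in\mathbb Z$ define $\iota_j:A\to H_P$ by $\iota_j(a)=a\,e^{-2\pi\mathrm ijp}$. Thus
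$$\iota_j\,{\rm Ch}(F)={\rm Ch}(\pi^*F\otimes\mathcal O(-j)).$$
By the Leray–Hirsch theorem, any $r$ consecutive $\iota_j$ give an isomorphism $A^r\to H_P$.

### 2.2 The transform

Let $\mathcal C=\{y\in\mathbb R_{>0}^r:\prod y_i=1\}$, with measure $d\nu=\prod_{i<r}dy_i/y_i$. For $|\arg z-{\rm Im}\,t/r|<\pi/2$ put
$$I(t,z;b)=\int_{\mathcal C}\exp\Big(-\frac{e^{t/r}}z\sum_i y_i\Big)\prod_i(e^{t/r}y_i)^{b_i}\,d\nu ,$$
and continue it analytically in $(t,\log z)$ (Lemma 1).

Let $r+\sum_{m\ge2}\gamma_m(\varepsilon)$, with $\deg\gamma_m=m$, be the Taylor series of the minimum on $\mathcal C$ of
$$W_\varepsilon=\sum_i(y_i-\varepsilon_i\log y_i).$$
Both $I$ and the $\gamma_m$ are symmetric, so we may substitute Chern roots by Taylor expansion. With $\zeta=e^{2\pi\mathrm i/r}$ and $u_j=r\zeta^j$, set
$$\sigma_j^0=u_j-\frac{2\pi\mathrm ij}{r}c_1(V)+\sum_{m\ge2}\zeta^{j(1-m)}\gamma_m(\delta)\in A\qquad(j\in\mathbb Z).$$
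Define the **kernels** $\kappa_j(z)\in H_P$ by
$$\pi_*(p^k\kappa_j)=(2\pi z)^{-\frac{r-1}2}e^{\sigma_j^0/z}\,(-z\partial_t)^kI(t+2\pi\mathrm ij,z;\delta/z)\big|_{t=0},\qquad 0\le k<r.\tag{3}$$
They depend only on the Chern classes of V.

Assume that X is convergent. For small $\xi=(x,s_0,\dots,s_{r-1})\in\mathbb C^\rho\times A^r$ put
$$\sigma_j=\sigma_j^0+s_{j\bmod r},\qquad S_j(z)=S_X(x,\sigma_j,z).$$
Define $Z_j(z)\in{\rm End}\,H_P$ by
$$Z_j\,\iota_k(a)=\kappa_k\cdot S_ka\qquad(j\le k<j+r).$$
Lemma 2 shows that at ξ = 0 every $Z_j$ equals $S^0:=S_P(0,0,z)$.

Let $\theta_j=\pi+2\pi j/r$ and $\Theta_j=[\theta_{j-1}-\frac\pi{2r},\,\theta_j+\frac\pi{2r}]$. Choose a smooth partition of unity $\chi_j(\theta)=\chi_0(\theta-2\pi j/r)$ with ${\rm supp}\,\chi_j\subset\Theta_j$. Choose a smooth cutoff $\chi_\infty(|z|)$ equal to 0 for $|z|\le1$ and to 1 for $|z|\ge2$. Put
$$G=\chi_\infty S^0+(1-\chi_\infty)\sum_j\chi_j(\arg z)Z_j,\qquad \Omega=(\partial_{\bar z}G)\,G^{-1}.$$
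Finally, with $d^2w$ denoting area measure, put
$$R(z)=1+\sum_{n\ge1}\frac1{\pi^n}\int_{\mathbb C^n}\frac{\Omega(w_n)\cdots\Omega(w_1)\;d^2w_1\cdots d^2w_n}{(w_n-w_{n-1})\cdots(w_2-w_1)(w_1-z)}.\tag{4}$$

### 2.3 Results

**Theorem A.** *Let X be convergent and let V be any vector bundle of rank r ≥ 2.*

1. *P is convergent.*
2. *For small ξ, Ω is single-valued, and (4) converges absolutely and uniformly in z. Put*
$$\tau(\xi)=\frac1\pi\int_{\mathbb C}R(w)\Omega(w)1\,d^2w\in H_P.$$
*Then $\xi\mapsto(x,\tau(\xi))$ is a biholomorphism between neighbourhoods of 0, and for all $z\in\widetilde{\mathbb C^*}$,*
$$S_P(x,\tau(\xi),z)=R(z)\,G(z).$$
3. *For each $j\in\mathbb Z$,*
$$S_P(x,\tau(\xi),z)\circ\iota_j=U_j(z)\,S_X(x,\sigma_j,z),$$
*where $U_j$ has an asymptotic expansion $\hat U_j\in{\rm Hom}(A,H_P)[[z]]$ as $z\to0$ in $|\arg z-2\pi j/r|\le\pi+\pi/2r$, uniformly in ξ. Up to a nonzero constant on each summand, $(\hat U_0,\dots,\hat U_{r-1})$ is the inverse of the Iritani–Koto isomorphism.*

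Suppose that $\mathsf E\star$ has distinct eigenvalues $\lambda_1,\dots,\lambda_N$ at $\tau\in M_Y$. Call $\psi\in\mathbb R$ *generic* if the numbers ${\rm Re}(\lambda_ie^{-\mathrm i\psi})$ are distinct, and number the eigenvalues so that these decrease. By [GGI, Prop. 2.5.1], there is a basis of solutions $\eta_i$, unique up to signs, such that $e^{\lambda_i/z}\eta_i$ tends to the $i$-th normalized idempotent in a sector slightly larger than $\psi-\pi\le\arg z\le\psi$.

We say that **Y satisfies Gamma II** if Y is convergent and, for some such τ and ψ, there is a full exceptional collection $(E_1,\dots,E_N)$ in $D^b(Y)$ with $\eta_i=S_Y{\rm Ch}(E_i)$. By isomonodromy and mutation, this then holds for all such τ and ψ ([GGI, Rem. 4.6.3], [GI, Rem. 4.13]). As in [HKLSu, §2], Y need not be Fano.

**Theorem B.** *If X satisfies Gamma II, so does ℙ(V) for every V.*

By the results recalled in §1, Gamma II therefore holds for every iterated projective bundle over a point, a Grassmannian, a quadric, a del Pezzo surface or a toric Fano manifold. Examples are the complete flag varieties of types A and C, all Bott–Samelson varieties, and all generalized Bott towers.

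Cotti's master functions at τ are the functions
$$\mathsf m_Y(\tau,z;a)=(2\pi z)^{\dim Y/2}\int_YS_Y(\tau,z)a,\qquad a\in H_Y .$$

**Theorem C.** *Let $V=\bigoplus\mathcal L_i$, with every $\mathcal L_i^\vee$ a nef line bundle and $c_1(X)+c_1(V)$ ample, and put $\delta_i=c_1(\mathcal L_i)$. Convergence of X is not assumed. For $h\in H^2(X)$, $t\in\mathbb C$, $j\in\mathbb Z$ and $a\in A$,*
$$\mathsf m_P(h+tp,z;\iota_ja)=\int_{\mathcal C}e^{-\sum v_i/z}\;\mathsf m_X\Big(h-\sum_i\delta_i\log v_i,\,z;\,a\Big)d\nu,$$
*where $\log v_i=\log y_i+(t+2\pi\mathrm ij)/r$. The integral converges absolutely for $|\arg z-({\rm Im}\,t+2\pi j)/r|<\pi/2$. The continuations of these integrals, for $0\le j<r$, span exactly the space of master functions of P at $h+tp$.*

## 3. The kernels

This section concerns only curves in fibres, and overlaps with [SS]. Write $|b|=\sum b_i$.

**Lemma 1.** *Let $m\in\mathbb Z_{\ge0}^r$, with m = 0 unless V is split. Then*
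$$I(t,z;\delta+m)=\pi_*\sum_{k\ge0}e^{-t(p-k)}\prod_i(p+\delta_i)\,\Gamma(p+\delta_i+m_i-k)\,z^{p+\delta_i+m_i-k}.$$

*Proof.* Take $z>0$ and $t$ real. The substitution $v_i=e^{t/r}y_i$ gives, for large ${\rm Re}\,\lambda$,
$$\int_{\mathbb R}e^{\lambda t}I(t,z;b)\,dt=\prod_i\Gamma(\lambda+b_i)z^{\lambda+b_i}.\tag{5}$$
For $b$ near $m$, apply Mellin inversion and move the contour to the left, as Stirling's formula permits. This writes $I$ as the sum over $k\ge0$ of the integrals of $\frac1{2\pi\mathrm i}e^{-\lambda t}\prod\Gamma(\lambda+b_i)z^{\lambda+b_i}$ over the circles $|\lambda+k|=1/2$. The sum converges for all $(t,\log z)$. Expand in $b-m$ and use
$$\pi_*f(p)=\frac1{2\pi\mathrm i}\oint \frac{f(\lambda)\,d\lambda}{\prod_i(\lambda+\delta_i)}.\qquad∎$$

Let $\boldsymbol\kappa_j=(\kappa_j,\dots,\kappa_{j+r-1}):A^r\to H_P$.

**Lemma 2.**

(a) *$S^0\iota_j(a)=\kappa_j\cdot S_X(0,\sigma_j^0,z)a$. In particular $\boldsymbol\kappa_j(z)$ is invertible for every z.*

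(b) *$\kappa_{j+r}(e^{2\pi\mathrm i}z)=(-1)^{r-1}\kappa_j(z)$.*

(c) *$\kappa_j$ has an asymptotic expansion $\hat\kappa_j\in H_P[[z]]$ in closed subsectors of $|\arg z-2\pi j/r|<\pi+\pi/r$, and $\hat{\boldsymbol\kappa}_j(0)$ is invertible.*

*Proof.* (a) At $x=0$ only curves in fibres contribute, so $L_P(0,tp,z)$ is $A$-linear. By [IK, Thm. 1.1] with the Novikov variables of X set to zero,
$$J(t,z):=L_P(0,tp,z)^{-1}1=e^{tp/z}\sum_{k\ge0}\frac{e^{kt}}{\prod_i\prod_{c=1}^k(p+\delta_i+cz)}.$$
For $k<r$, the $k$-th quantum power of $p$ is $p^k$ by degree. Hence $L_P^{-1}p^k=(z\partial_t)^kJ$, and adjointness gives
$$\pi_*(p^kL_P\phi)=\pi_*\big(\phi\cdot(-z\partial_t)^kJ(t,-z)\big)\qquad(\phi\in H_P).$$
We also have
$$z^{c_1(P)}\widehat\Gamma_P=z^{c_1(X)}\widehat\Gamma_X\prod_i z^{p+\delta_i}\Gamma(1+p+\delta_i),\qquad \pi_*z^{-\mu}=z^{-\frac{r-1}2}z^{-\mu}\pi_*,$$
$$z^DJ(t,-z)=\sum_{k\ge0} e^{-t(p-k)}z^{-rk}\prod_i\frac{\Gamma(p+\delta_i-k)}{\Gamma(p+\delta_i)}.$$
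Multiplication by $e^{-2\pi\mathrm ijp}$ replaces $t$ by $t+2\pi\mathrm ij$ in the last sum. Lemma 1 therefore gives
$$\pi_*\big(p^kS_P(0,tp,z)\iota_ja\big)=(2\pi z)^{-\frac{r-1}2}(-z\partial_t)^kI(t+2\pi\mathrm ij,z;\delta/z)\,S_X(0,0,z)a.\tag{6}$$
Set $t=0$ and compare with (3).

(b) Write $I=e^{t|b|/r}g(w;b)$, where $w=e^{t/r}/z$ and $g=\int_{\mathcal C}e^{-w\sum y_i}y^b\,d\nu$. Replacing $(j,z)$ by $(j+r,e^{2\pi\mathrm i}z)$ fixes $w$ and multiplies $I$ in (3) by $e^{2\pi\mathrm ic_1(V)/z}$. This factor cancels because $\sigma^0_{j+r}=\sigma^0_j-2\pi\mathrm ic_1(V)$. The power of $z$ supplies the sign.

(c) We first recall a proof of the classical asymptotics of the Meijer function $g$. By (5),
$$\prod_i\big(b_i-|b|/r-r^{-1}w\partial_w\big)g=w^rg.$$
Write $g=\int_r^\infty e^{-wu}f(u;b)\,du$, where $f\,du$ is the push-forward of $y^bd\nu$ by $\sum y_i$. By injectivity of the Laplace transform,
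$$\prod_i\big(b_i-|b|/r+r^{-1}\partial_u\circ u\big)f=\partial_u^rf.$$
This equation is singular only at the points $u_k$ and at ∞, and ∞ is a regular singularity. By the Morse lemma, near $u=r$ the function $f$ is $(u-r)^{(r-3)/2}$ times a function holomorphic in $(u,b)$.

The sector $|\arg(u-r)|<\pi/2+\pi/r$ contains no singular point. So $f$ continues to it with polynomial growth, locally uniformly in $b$. Rotate the ray of integration and apply Watson's lemma. Then $e^{rw}w^{(r-1)/2}g$ has an expansion in powers of $1/w$ in closed subsectors of $|\arg w|<\pi+\pi/r$, locally uniformly in $b$.

This expansion can be differentiated in $w$ and $b$. Hence $\kappa_j$ has an expansion in $H_P((z))$ in the stated sector. It suffices to exclude negative powers on the ray $w=\zeta^j/z>0$. With $\delta=\zeta^j\varepsilon$, the right side of (3) is
$$(2\pi z)^{-\frac{r-1}2}\int_{\mathcal C}e^{-w(W_\varepsilon-\min W_\varepsilon)}\,Q_k(y,\varepsilon,z)\,d\nu,$$
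where $Q_k$ is a polynomial with $Q_k(y,0,0)=(\zeta^j\sum y_i/r)^k$.

For small real ε, $W_\varepsilon$ is proper and has positive definite Hessian in the coordinates $\log y_i$. Laplace's method with parameters gives an expansion in nonnegative powers of $z$, which can be differentiated in ε. At ε = 0 its constant term is $r^{-1/2}e^{-\pi\mathrm ij(r-1)/r}\zeta^{jk}$. So, modulo nilpotents, $\hat{\boldsymbol\kappa}_j(0)$ is a Vandermonde matrix with rescaled columns, and is invertible. ∎

## 4. Convergence of the series

**Lemma 3.** *For small ξ, G is invertible, and Ω is single-valued, holomorphic in ξ and supported in |z| ≤ 2. There are c, C > 0 with*
$$\|\Omega\|\le C|\xi|e^{-c/|z|}.$$
*The same bound holds for $GZ_j^{-1}-1$ when $|z|\le1$ and $\arg z\in\Theta_j$.*

*Proof.* **Monodromy.** We have $S_Y(e^{2\pi\mathrm i}z)=S_Y(z)\mathsf M_Y$, with $\mathsf M_Y=(-1)^{\dim Y}e^{2\pi\mathrm ic_1(Y)}$. The divisor equation gives
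$$S_{k+r}=S_k\,e^{2\pi\mathrm ic_1(V)}.\tag{7}$$
Since $c_1(P)=c_1(X)+c_1(V)+rp$,
$$\mathsf M_P\,\iota_{k+r}(a)=(-1)^{r-1}\iota_k\big(\mathsf M_Xe^{2\pi\mathrm ic_1(V)}a\big).$$
With Lemma 2(b), these identities give $Z_{j+r}(e^{2\pi\mathrm i}z)=Z_j(z)\mathsf M_P$. Thus $G(e^{2\pi\mathrm i}z)=G(z)\mathsf M_P$. So Ω is single-valued wherever it is defined, and only finitely many $j$ need to be estimated.

**Jumps.** Put $e_k={\rm Ch}(\Lambda^kV^\vee)$. The Koszul relation $\prod_i(1-e^{-2\pi\mathrm i(p+\delta_i)})=0$ says that
$$\sum_{k=0}^r(-1)^k\iota_{j+k}(e_ka)=0 .$$
Put $T_{jk}=S_{j+k}\,e_k\,S_j^{-1}$. By (7), $T_{jr}=1$. The operator $Z_{j+1}Z_j^{-1}$ fixes $\kappa_ka$ for $j<k<j+r$, and it sends $\kappa_ja$ to $-\sum_{k=1}^r(-1)^k\kappa_{j+k}T_{jk}a$. At ξ = 0 it is the identity. Hence $\Delta_j=Z_{j+1}Z_j^{-1}-1$ satisfies
$$\Delta_j(\kappa_ja)=-\sum_{k=1}^{r-1}(-1)^k\kappa_{j+k}\,\big(T_{jk}-T_{jk}|_{\xi=0}\big)a.\tag{8}$$

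**Decay.** On $\Theta_j\cap\Theta_{j+1}$ we have $z=-|z|\zeta^je^{\mathrm i\vartheta}$ with $|\vartheta|\le\pi/2r$. For $0<k<r$ we have $|\arg(1-\zeta^k)|\le\pi/2-\pi/r$. Therefore, for some $c>0$,
$${\rm Re}\,\frac{u_j-u_{j+k}}z\le-\frac{6c}{|z|}.$$

At ξ = 0, the operator $\mathsf E\star_{\sigma_j}-u_j$ is cup product with a class of positive degree. After rescaling the norm on the graded pieces of $A$, its norm is less than $c$, and this persists for small ξ. Gronwall's inequality, applied to the qDE along rays starting from $|z|=1$, gives
$$\|(e^{u_j/z}S_j)^{\pm1}\|\le Ce^{2c/|z|}$$
for $|z|\le1$ and bounded $\arg z$. Hence $\|T_{jk}\|\le Ce^{-2c/|z|}$ on the overlap, for $0<k<r$.

By Lemma 2, $\boldsymbol\kappa_j^{\pm1}$ is bounded for $|z|\le1$ and $\arg z\in\Theta_j$. So (8) and the Schwarz lemma in ξ give $\|\Delta_j\|\le C|\xi|e^{-2c/|z|}$ on the overlap.

For $|z|\le1$ we have $G=(1+\chi_{j+1}\Delta_j)Z_j$ on this overlap, and $G$ is one of the $Z_j$ away from the overlaps. Since $|\partial_{\bar z}\chi_{j+1}|\le C/|z|$, the claims follow for $|z|\le1$. For $1\le|z|\le2$, we have $G=S^0+O(|\xi|)$ in the $C^1$ norm. For $|z|\ge2$, $G=S^0$. ∎

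Since $\frac1\pi\int_{|w|\le2}|w-z|^{-1}d^2w\le4$, the $n$-th term of (4) is absolutely bounded by $(4\sup\|\Omega\|)^n$. Thus for small ξ the series converges. Its sum $R$ is bounded and continuous in $z$, holomorphic in ξ, and satisfies
$$R(z)=1+\frac1\pi\int\frac{R(w)\Omega(w)}{w-z}\,d^2w.\tag{9}$$
It follows that $\partial_{\bar z}R=-R\Omega$ as distributions. Therefore $\partial_{\bar z}(RG)=0$, and $RG$ is holomorphic on $\widetilde{\mathbb C^*}$.

Now insert
$$\frac1{w-z}=\sum_{n<N}\frac{z^n}{w^{n+1}}+\frac{z^N}{w^N(w-z)}$$
in (9). Each $w^{-N}\Omega$ is bounded. So $R$ has an asymptotic expansion $\hat R\in{\rm End}(H_P)[[z]]$ at $z=0$, in all directions and uniformly in ξ.

## 5. Proof of Theorem A

### 5.1 The formal decomposition

We use the following theorem [IK, Thms. 1.7 and 5.1]. Here $q$ is the Novikov variable of a line in a fibre, and $Q$ is that of the base.

**Theorem (Iritani–Koto).** *There are an invertible formal change of variables $\tau\mapsto(\varsigma_0,\dots,\varsigma_{r-1})$ over $\mathbb C((q^{-1/r}))[[Q]]$, and an isomorphism $\Phi=(\Phi_j)$ over $\mathbb C[z]((q^{-1/2r}))[[Q,\tau]]$, from the quantum connection of P to the direct sum of the pull-backs by $\varsigma_j$ of the quantum connection of X. The Novikov variable of X is $q^{-c_1(V)\cdot d/r}Q^d$. Both ς and Φ are homogeneous, with $\deg q=2r$. At $Q=\tau=0$, with $q_j=\zeta^jq^{1/r}$ and $0\le k<r$,*
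$$\varsigma_j=rq_j-\tfrac{2\pi\mathrm ij}rc_1(V)+O(q^{-1/r}),\qquad \Phi_j(p^ka)=r^{-1/2}q_j^{\,k-\frac{r-1}2}\big(a+O(q^{-1/r})\big).$$

By homogeneity, the coefficient of a monomial in $Q,\tau,z$ in any entry is a monomial in $q$. So we may set $q^{1/2r}=1$ and $Q^d=x^d$, obtaining series over $\mathbb C[[z,x,\tau]]$.

We also set the odd coordinates to zero and keep the even-to-even block of Φ. It still intertwines the connections, since they preserve parity, and it is invertible by the leading-term formula. Let $\varsigma_j^0$ and $\Phi^0$ be the values at $x=\tau=0$.

**Lemma 4.** *We have $\varsigma_j^0=\sigma_j^0$ and $\Phi^0\hat{\boldsymbol\kappa}_0={\rm diag}(\mathsf c_0,\dots,\mathsf c_{r-1})$, with $\mathsf c_j\in\mathbb C^*$.*

*Proof.* If $T\in{\rm End}\,A$ raises $D$ by $e$, give $z^nT$ the weight $n+e$. Thus $z\partial_z+{\rm ad}\,\mu$ is multiplication by the weight.

By homogeneity and the leading-term formulas, $a\mapsto\Phi^0_j(p^ka)$ is a scalar plus terms of positive weight. Also $\varsigma^0_j$ and $\sigma^0_j$ agree in $H^0\oplus H^2$. Multiplication by any element of $A[[z]]$ is a scalar plus terms of positive weight. Hence so is each block $N_{ij}$ of $N=\Phi^0\hat{\boldsymbol\kappa}_0$.

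By Lemma 2, $N$ is an invertible formal gauge transformation between the two sums of qDEs:
$$z\partial_zN_{ij}+[\mu,N_{ij}]=z^{-1}\big(\mathsf E(\varsigma_i^0)N_{ij}-N_{ij}\mathsf E(\sigma_j^0)\big).$$
For $i\neq j$, the operator applied to $N_{ij}$ in the parentheses is $u_i-u_j$ plus a nilpotent operator. Looking at the lowest power of $z$ gives $N_{ij}=0$.

Put $B=e^{(\varsigma_j^0-u_j)/z}N_{jj}\,e^{-(\sigma_j^0-u_j)/z}$. Then
$$(z\partial_z+{\rm ad}\,\mu)B=z^{-1}[c_1(X),B].$$
The operator $z^{-1}{\rm ad}\,c_1(X)$ is nilpotent and preserves weights. So $B$ is pure of weight zero. The two exponentials have nonnegative weights, and their weight-zero parts are mutually inverse. Hence $B$ is a scalar $\mathsf c_j$, which is nonzero since $N$ is invertible.

Thus $N_{jj}=\mathsf c_je^{(\sigma_j^0-\varsigma_j^0)/z}$. As $N_{jj}$ has no negative powers of $z$, we get $\sigma^0_j=\varsigma^0_j$. ∎

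The equations $s_j=\varsigma_j(x,\tau)-\sigma_j^0$ can therefore be solved by a formal series $\tau=\tau^{\rm f}(\xi)$ with $\tau^{\rm f}(0)=0$.

### 5.2 Comparison of two factorizations

Consider solutions $K$ of (1) that are power series centred at a point $(0,\tau^0)$, have constant term 1, and have coefficients that are Laurent series in $z$ or in $1/z$. Such a solution is unique, and its nonconstant coefficients lie in $z^{-1}{\rm End}(H_Y)[z^{-1}]$.

Indeed, the first equation of (1) determines each coefficient involving $\tau-\tau^0$ from lower ones. The second determines the coefficient of $x^m$, because for $m_l>0$ the operator $m_l+z^{-1}{\rm ad}\,\omega_l$ has an inverse polynomial in $z^{-1}$.

This observation applies to
$$K_P=L_P(x,\tau,z)L_P(0,0,z)^{-1}\quad\text{and}\quad K_k=L_X(x,\sigma_k,z)L_X(0,\sigma_k^0,z)^{-1}.$$
Put $\mathbf K=\bigoplus_{k=0}^{r-1}K_k$. By Lemma 4, $\Phi^0$ is $A$-linear, so it commutes with the $\omega_l$. Since Φ intertwines the connections, $\Phi^{-1}\mathbf K\Phi^0$ solves (1) for P under the substitution $\sigma_k=\varsigma_k(x,\tau)$. By uniqueness it equals $K_P$.

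The matrix ${\rm diag}(\mathsf c_j)$ commutes with $\mathbf K$. So in ${\rm End}(H_P)((z))[[\xi]]$,
$$K_P(x,\tau^{\rm f}(\xi))=\Phi^{-1}\Phi^0\cdot\hat{\boldsymbol\kappa}_0\mathbf K\hat{\boldsymbol\kappa}_0^{-1}.\tag{10}$$

On the analytic side, put $K^{\rm an}=RG(S^0)^{-1}$. It is single-valued and holomorphic for $z\neq0$. It equals $R$ for $|z|\ge2$, so it is holomorphic at ∞ with value 1. At ξ = 0 it equals 1. For $|z|\le1$,
$$K^{\rm an}=R\sum_j\chi_j\,\boldsymbol\kappa_j\Big(\bigoplus_{k=j}^{j+r-1}K_k\Big)\boldsymbol\kappa_j^{-1}.$$

Hence each Taylor coefficient of $K^{\rm an}$ in ξ has polynomial growth at $z=0$. The nonconstant ones therefore lie in $z^{-1}{\rm End}(H_P)[z^{-1}]$. On the central ray of $\Theta_0$ only $\chi_0$ is nonzero. Taking asymptotic expansions there gives
$$K^{\rm an}=\hat R\cdot\hat{\boldsymbol\kappa}_0\mathbf K\hat{\boldsymbol\kappa}_0^{-1}.\tag{11}$$

By (10) and (11),
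$$K^{\rm an}K_P^{-1}=\hat R\,(\Phi^0)^{-1}\Phi .$$
The left side is 1 plus negative powers of $z$. The right side has no negative powers. So both sides equal 1:
$$K^{\rm an}(\xi)=K_P(x,\tau^{\rm f}(\xi)),\qquad \hat R=\Phi^{-1}\Phi^0.\tag{12}$$

### 5.3 Conclusion

**Part 2.** Apply the first identity of (12) to $1\in H_P$ and compare coefficients of $z^{-1}$, using (9). This shows that $\tau^{\rm f}$ is the Taylor series of the holomorphic function $\tau(\xi)$. So $\xi\mapsto(x,\tau(\xi))$ is a local biholomorphism. By (12), $K_P$ converges near $x=\tau=0$, and $S_P=K_PS^0=RG$.

**Part 1.** By (1), $\phi_\alpha\star$ is the coefficient of $z^{-1}$ in $-\partial_\alpha K_P$. So the quantum product of P converges as a power series in $(x,\tau)$.

Fix the insertions and $d=\pi_*\beta$. A line in a fibre has first Chern number $r\ne0$, so the dimension axiom allows at most one β. Each Taylor coefficient of $\int_P(\phi_{\alpha_1}\star\phi_{\alpha_2})\phi_{\alpha_3}$ is thus a single Gromov–Witten invariant divided by a multi-index factorial. Cauchy's inequalities give the required bound.

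**Part 3.** Put $U_k=S_P\,\iota_k\,S_k^{-1}$. If $j\le k<j+r$, then $U_k=R\,(GZ_j^{-1})\,\kappa_k$. By Lemmas 2 and 3, $U_k\sim\hat R\hat\kappa_k$ for $\arg z\in\Theta_j$. The union of these $r$ intervals $\Theta_j$ is the stated range of $\arg z$. Finally, (12) and Lemma 4 give $\hat R\hat{\boldsymbol\kappa}_0=\Phi^{-1}{\rm diag}(\mathsf c_j)$. ∎

## 6. Proof of Theorem B

The following criterion needs only upper bounds on one ray. Compare the criteria in [HK] and [HKLSo].

**Lemma 5.** *Let $\tau\in M_Y$ have distinct eigenvalues $\lambda_i$, ordered by a generic ψ. Suppose that the members of a full exceptional collection can be labelled $F_1,\dots,F_N$, not necessarily in their exceptional order, so that each $e^{\lambda_i/z}S_Y{\rm Ch}(F_i)$ is bounded as $z\to0$ with $\arg z=\psi$. Then Y satisfies Gamma II.*

*Proof.* The Poincaré pairing $[\eta,\eta')=(\eta(e^{-\pi\mathrm i}z),\eta'(z))$ of two solutions is independent of $z$. By [Ir09, GGI],
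$$[S_Y{\rm Ch}\,E,\;S_Y{\rm Ch}\,F)=\chi(E,F).$$
Letting $z\to0$ with $\arg z=\psi$ gives $[\eta_i,\eta_i)=1$, and $[\eta_i,\eta_k)=0$ for $i>k$.

The space $\mathcal F_i={\rm span}(\eta_1,\dots,\eta_i)$ consists of the solutions η for which $e^{\lambda_i/z}\eta$ is bounded on the ray. The classes ${\rm Ch}(F_k)$ are linearly independent. So the solutions attached to $F_1,\dots,F_i$ span $\mathcal F_i$.

Move $F_N$ to the last position by right mutations. This leaves the other objects unchanged. Then move $F_{N-1}$ to position $N-1$, and so on. We obtain a full exceptional collection $(E_1,\dots,E_N)$ with $\langle E_1,\dots,E_i\rangle=\langle F_1,\dots,F_i\rangle$ for all $i$.

Both $S_Y{\rm Ch}(E_i)$ and $\eta_i$ lie in the line $\{\eta\in\mathcal F_i:[\eta,\mathcal F_{i-1})=0\}$, and both have self-pairing 1. So they agree up to sign, and a shift of $E_i$ corrects the sign. ∎

Now suppose that X satisfies Gamma II. By Theorem A, P is convergent. The points with distinct eigenvalues form the complement of a proper analytic subset of $M_X$. So we can choose a small ξ, with all $x_l\ne0$, such that each point
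$$\tilde\sigma_j=\sigma_j+\sum_l\omega_l\log x_l\qquad(0\le j<r)$$
has distinct eigenvalues $\lambda_{j,n}$. These lie near $u_j$, so they are also distinct for different $j$.

The map $\Phi|_{z=0}$ conjugates Euler multiplication on P to the direct sum of the Euler multiplications on X. The resulting identity of characteristic polynomials is an identity of convergent series. Hence the $\lambda_{j,n}$ are the eigenvalues of P at $\tilde\tau=\tau(\xi)+\sum\omega_l\log x_l$.

Choose $\psi\in\Theta_0$ generic for these eigenvalues. Gamma II for X at $\tilde\sigma_j$ gives a full exceptional collection $(F_{j,n})_n$ with $e^{\lambda_{j,n}/z}S_X(\tilde\sigma_j,z){\rm Ch}(F_{j,n})$ bounded on the ray $\arg z=\psi$. Since $\iota_j$ is $A$-linear, (2) and Theorem A(3) give
$$S_P(\tilde\tau,z)\,{\rm Ch}(\pi^*F_{j,n}\otimes\mathcal O(-j))=U_j(z)\,S_X(\tilde\sigma_j,z)\,{\rm Ch}(F_{j,n}),$$
with $U_j$ bounded on that ray.

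By Orlov's theorem [Or], the objects $\pi^*F_{j,n}\otimes\mathcal O(-j)$, taken with $j$ decreasing, form a full exceptional collection on P. Lemma 5 applies. ∎

## 7. Proof of Theorem C

Both X and P are Fano. Write
$$L_X(h,z)^{-1}1=e^{h/z}\sum_de^{h\cdot d}J_d(z),\qquad m_i=-\delta_i\cdot d\ge0 .$$
Brown's mirror theorem [Br] says that the series
$$e^{(h+tp)/z}\sum_d\sum_{k\ge0}e^{h\cdot d+kt}J_d(z)\prod_i\frac{\prod_{c\le0}(p+\delta_i+cz)}{\prod_{c\le k-m_i}(p+\delta_i+cz)}$$
is an I-function of P. In particular it equals $L_P(h+tp,z)^{-1}1$ provided that it is $1+(h+tp)/z+O(z^{-2})$. Terms with $k<0$ vanish, since they contain the factor $\prod(p+\delta_i)$.

The $(d,k)$ term is homogeneous of degree $-rk-(c_1(X)+c_1(V))\cdot d$, where $z$ and divisor classes have degree one. For $(d,k)\ne(0,0)$ this degree is negative, and it equals −1 only if $k=0$. In that case the term is either $J_d=O(z^{-2})$, or is divisible by some $p+\delta_i$ and so is again $O(z^{-2})$. The proviso therefore holds.

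Repeat the computation of (6) for each $d$, using Lemma 1 with $m=(m_i)$. This gives
$$\mathsf m_P(h+tp,z;\iota_ja)=(2\pi z)^{\frac{\dim X}2}\sum_d\int_XI(t+2\pi\mathrm ij,z;m+\delta/z)\,e^{h\cdot d-h/z}J_d(-z)\,S_X(0,0,z)a.$$
Without the factor $I$, the right side is $\mathsf m_X(h,z;a)$. Replacing $h$ by $h-\sum\delta_i\log v_i$ multiplies its $d$-th term by $\prod v_i^{m_i+\delta_i/z}$. So it remains only to interchange $\sum_d$ and $\int_{\mathcal C}$.

Gronwall's inequality gives $\|L_X(h,z)^{-1}\|\le Ce^{C/|z|}$ for $0<|z|\le1$ and bounded $h$. Taking Fourier coefficients in $h\in\mathrm iH^2(X,\mathbb R)$ gives a bound of the same form for every $J_d(z)$, uniformly in $d$.

Put $n=c_1(X)\cdot d$. By homogeneity, $J_d(z)=z^{-n-D}J_d(1)$. For $d\neq0$, the choice $z=1/n$ yields $\|J_d(1)\|\le C^n/n!$.

Since $c_1(X)+c_1(V)$ is ample, $\sum m_i\le\epsilon n$ for a fixed $0<\epsilon<1$. The number of classes $d$ with given $n$ grows polynomially. For fixed $h,t,z,j$, the sum of the absolute values of the terms of $\mathsf m_X(h-\sum\delta_i\log v_i,z;a)$ is therefore at most
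$$C\exp\big(C(\max_i y_i)^\epsilon\big).$$
In the stated sector $|e^{-\sum v_i/z}|\le e^{-c\sum y_i}$ with $c>0$, so Fubini's theorem applies. The last assertion of the theorem follows from $H_P=\bigoplus_{j=0}^{r-1}\iota_j(A)$. ∎

## References

- [Br] J. Brown, *Gromov–Witten invariants of toric fibrations*, IMRN (2014).
- [Co] G. Cotti, *Generalized Mittag–Leffler functions, Borel–Laplace multitransforms, and quantum differential equations of Fano varieties*, arXiv preprint, June 2025.
- [FZ] B. Fang, P. Zhou, *Gamma II for toric varieties from integrals on T-dual branes and homological mirror symmetry*, arXiv:1903.05300.
- [GGI] S. Galkin, V. Golyshev, H. Iritani, *Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures*, Duke Math. J. 165 (2016).
- [GI] S. Galkin, H. Iritani, *Gamma conjecture via mirror symmetry*, Adv. Stud. Pure Math. 83 (2019).
- [HK] X. Hu, H.-Z. Ke, *Gamma conjecture II for quadrics*, Adv. Math. (2023).
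- [HKLSo] J. Hu, H.-Z. Ke, C. Li, J. Song, *Gamma conjectures for Milnor hypersurfaces*, arXiv:2610.31150.
- [HKLSu] J. Hu, H.-Z. Ke, C. Li, Z. Su, *Gamma conjecture II via global Gamma-I*, arXiv:2606.07418.
- [HYZZ] T. Hinault, T. Y. Yu, C. Zhang, S. Zhang, *Decomposition and framing of F-bundles and applications to quantum cohomology*, arXiv:2411.02266.
- [IK] H. Iritani, Y. Koto, *Quantum cohomology of projective bundles*, arXiv:2307.03696.
- [Ir07] H. Iritani, *Convergence of quantum cohomology by quantum Lefschetz*, J. reine angew. Math. 610 (2007).
- [Ir09] H. Iritani, *An integral structure in quantum cohomology and mirror symmetry for toric orbifolds*, Adv. Math. 222 (2009).
- [Ir23] H. Iritani, *Gamma classes and quantum cohomology*, arXiv:2307.15938.
- [Ir26] H. Iritani, *Convergence of Gromov–Witten potentials by localization*, arXiv:2611.41362.
- [KKPY] L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, *Birational invariants from Hodge structures and quantum multiplication*, arXiv:2508.05105.
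- [Ko] Y. Koto, *Convergence and analytic decomposition of quantum cohomology of toric bundles*, arXiv:2204.06473.
- [Li] X. Li, *Gamma conjecture II and explicit Stokes data for a quadric projective bundle*, arXiv:2610.13331.
- [LLYZ] C. Li, Z. Liu, T. Y. Yu, C. Zhang, *Convergence and semisimplicity of big quantum cohomology of flag varieties*, arXiv:2610.28418.
- [Or] D. Orlov, *Projective bundles, monoidal transformations, and derived categories of coherent sheaves*, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).
- [SS] Y. Shen, M. Shoemaker, *Quantum spectrum and Gamma structure for standard flips*, arXiv:2502.08762.
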